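# Fluctuation exponents for Brownian motion in a time-dependent Gaussian potential with long-range correlation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the quenched behavior of the parabolic Anderson model on $\mathbb R^d$ whose potential is white in time and has spatial covariance $|x|^{-\alpha}$. For every $d\ge1$ and $0<\alpha<1/2$, we show that $\log u(t,x)$ has fluctuations of exact order $t^{(2-\alpha)/(4+\alpha)}$ and that the associated polymer wanders to distance $t^{3/(4+\alpha)}$. For $d=1$ and $1/2\le\alpha<1$ the exponents are $1/3$ and $2/3$. This proves the phase diagram predicted by Medina, Hwa, Kardar and Zhang [*Phys. Rev. A* **39** (1989) 3053–3075] for the one-dimensional KPZ equation with spatially fractional noise.

## 1. Introduction

Consider the parabolic Anderson model
$$\partial_tu(t,x)=\tfrac12\Delta u(t,x)+V(t,x)u(t,x),\qquad u(0,x)=1,\tag{1.1}$$
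in the Itô sense, where $V$ is the centered generalized Gaussian field with
$$\operatorname{Cov}\big(V(s,x),V(t,y)\big)=\delta_0(s-t)\,|x-y|^{-\alpha},\qquad 0<\alpha<1.\tag{1.2}$$
The equation is well posed [11], and $\log u$ is the Hopf–Cole solution of the Kardar–Parisi–Zhang (KPZ) equation. When $d=1$, $V$ is a multiple of the noise that is white in time and fractional in space, with Hurst index $H=1-\alpha/2$. A coupling constant in front of $V$ can be removed by scaling.

By the Feynman–Kac formula and time reversal, $u(t,x)$ has the law of
$$Z_t=\mathbb E_0:\!\exp\!:\Big\{\int_0^tV(s,B_s)\,ds\Big\}.$$
Here $\mathbb E_0$ averages over a Brownian motion $B$ started at $0$, and the Wick exponential is defined in Section 2. Normalizing the weight gives the polymer measure (see also [6]). We write $\mathbf P_t$ for its average over $V$. By superadditivity, the limits
$$\lambda=\lim_{t\to\infty}t^{-1}\mathbb E\log Z_t,\qquad \Lambda(p)=\lim_{t\to\infty}t^{-1}\log\mathbb EZ_t^p\quad(0<p\le1)$$
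exist.

For time-independent generalized Gaussian potentials, Chen [8] found the precise quenched growth of $u$. He named the time-dependent case, including the KPZ equation, as the next challenge. In that case the spatial maxima at a fixed time are well understood [9, 10]. At large times $\log u$ grows linearly, and the main question is the size of $\log u(t,x)-\lambda t$. For space–time white noise in $d=1$ it is $t^{1/3}$ [2, 4]. Those proofs rest on exact formulas or on an explicit invariant measure, and neither is known for (1.2).

Medina, Hwa, Kardar and Zhang [18] predicted that, when the correlation decays slowly enough, the fluctuation exponent and the wandering exponent are
$$\chi=\frac{2-\alpha}{4+\alpha},\qquad \xi=\frac3{4+\alpha}.\tag{1.3}$$
For $d=1$ they predicted (1.3) when $\alpha<1/2$, and the white-noise values $1/3$ and $2/3$ otherwise.

The closest rigorous work is that of Lacoin [16]. For continuous covariances decaying like $|x|^{-\alpha}$, he showed that the wandering exponent lies between $3/(4+\alpha)$ and $3/4$. Dembin, Elboim and Peled [13] proved (1.3) at zero temperature for fractional Brownian potentials, which correspond to $-2<\alpha<0$. There $\chi>1/2$. For $\alpha>0$ one has $\chi<1/2$, so the linear variance bound must be improved by a precise power of $t$. Power improvements of that bound have recently been obtained for rotationally invariant first passage percolation [3, 5].

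Throughout, $c,C>0$ depend only on $d$ and $\alpha$, and $\asymp$ means that the ratio lies between $c$ and $C$.

**Theorem 1.1.** *Let $d\ge1$ and $0<\alpha<1/2$. For all $t\ge1$ and $x\in\mathbb R^d$,*
$$\mathbb E\exp\big\{ct^{-\chi}|\log u(t,x)-\lambda t|\big\}\le C,\qquad \operatorname{Var}\log u(t,x)\asymp t^{2\chi}.\tag{1.4}$$
*For all $R\ge1$,*
$$\mathbf P_t\Big\{\max_{s\le t}|B_s|\ge Rt^\xi\Big\}\le Ce^{-cR^2},\qquad \mathbf P_t\Big\{\max_{s\le t}|B_s|\le t^\xi/R\Big\}\le CR^{-\alpha/2}.\tag{1.5}$$
*Moreover, $\Lambda(p)-\lambda p\asymp p^{(4+\alpha)/(2-\alpha)}$ as $p\to0^+$.*

The next theorem shows that the threshold $1/2$ is sharp on the line.

**Theorem 1.2.** *Let $d=1$ and $1/2\le\alpha<1$. As $t\to\infty$ and $p\to0^+$,*
$$\operatorname{Var}\log u(t,x)=t^{2/3+o(1)},\qquad \mathbf E_t\max_{s\le t}|B_s|=t^{2/3+o(1)},\qquad \Lambda(p)-\lambda p=p^{3+o(1)}.$$
*The three upper bounds hold in every dimension.*

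Thus the KPZ equation on the line with spatial Hurst index $H\in(1/2,1)$ has fluctuation exponent
$$\max\Big\{\frac13,\ \frac H{3-H}\Big\},$$
with a transition at $H=3/4$. For $d\ge2$, (1.3) is expected to persist somewhat beyond $\alpha=1/2$. We do not locate that threshold, and we do not treat limit laws or noise that is fractional in time.

We now describe the proof and its relation to earlier work.

(1) *One scale for all quantities.* We define a scale $\sigma(t)$ from the fractional moments and show that it controls the fluctuations and the wandering. The tools are a convexity theorem of W.-K. Chen [7] and a coarse graining in the spirit of Alexander [1]. Record scales are used as in Basu, Sidoravicius and Sly [5].

(2) *A limit without correlation.* If $\sigma(t)\gg t^\chi$, the long-range part of $V$ is negligible. Rescaling then produces a zero-temperature model, formally similar to the directed landscape [12], in which separated regions are independent.

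(3) *The optimal path is almost a martingale.* In that model, shear invariance can be applied to separated regions one at a time. It follows that the optimal path has no mean acceleration, given an earlier position, except when it passes close to a geodesic with a different history. If the fluctuation exponent exceeds $1/3$, these encounters are too rare for the path to wander as far as it must. To count them, we exclude thin excursions by a correlation inequality, as Ganguly and Hammond [14] do for Brownian last passage percolation. We exclude multiple near-ties by averaging over shears, a symmetry that is also central in [13].

(4) *Lower bounds.* The bound $t^\chi$ follows the argument of [16]. The bound $t^{1/3}$ uses Brownian boundary data, as in [4], and a cancellation in Gaussian integration by parts of the kind found by Gu and Quastel [15] for white noise.

## 2. The fluctuation scale

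Let $\psi\ge0$ be smooth, radially nonincreasing and supported in $\{|x|\le1/2\}$. Put
$$\gamma_{a,b}(x)=\int_a^b(\psi*\psi)(x/l)\,l^{-1-\alpha}\,dl,$$
and normalize $\psi$ so that $\gamma_{0,\infty}(x)=|x|^{-\alpha}$. Then $V$ splits into potentials $V_{a,b}$ with spatial covariances $\gamma_{a,b}\ge0$, independent for disjoint ranges $(a,b)$. The kernel $\gamma_{0,r}$ vanishes for $|x|\ge r$, and
$$cr^{-\alpha}1_{\{|x|\le r\}}\le\gamma_{r,\infty}(x)\le Cr^{-\alpha},\qquad \gamma_{r,\infty}(0)-\gamma_{r,\infty}(x)\le Cr^{-2-\alpha}|x|^2.\tag{2.1}$$

For a measure $\nu$ on paths over $[0,t]$, define
$$Z(\nu)=\lim_{a\to0^+}\int\exp\Big\{\int_0^tV_{a,\infty}(s,B_s)\,ds-\frac t2\gamma_{a,\infty}(0)\Big\}\nu(dB).$$
By Lemma A.1, the limit exists for the measures used below. Gaussian identities are always applied with $a>0$, before passing to the limit. Wiener measure gives $Z_t$. We write $Z(s,x;t,y)$ when $\nu$ is the probability law of the Brownian bridge from $(s,x)$ to $(t,y)$.

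We use three facts, in which $\nu$ is Wiener measure or a bridge law.

**(Z1)** The potential is independent over disjoint time intervals, and $V(s,x+f(s))$ has the law of $V$ for deterministic $f$. In particular, $(x,y)\mapsto Z(s,x;t,y)$ is stationary on $\mathbb R^{2d}$. For any partition $(t_i)$ of $[0,t]$,
$$Z(\nu)=\int\prod_iZ(t_{i-1},B_{t_{i-1}};t_i,B_{t_i})\,\nu(dB).\tag{2.2}$$

**(Z2)** If $l$ is a linear functional of the path, centered with variance $v$ under $\nu$, then $Z(e^{l-v/2}\nu)$ has the law of $Z(\nu)$. This follows from (Z1) and the Cameron–Martin formula.

**(Z3)** Write $[Y]_\theta=\theta^{-1}\log\mathbb EY^\theta$ and $[Y]_0=\mathbb E\log Y$. Then $\theta\mapsto[Z(\nu)]_\theta$ is finite and convex on $\mathbb R$ (Lemma A.1).

### 2.1. Fractional moments

Set
$$G_t(\theta)=[Z(0,0;t,0)]_\theta-\lambda t,\qquad \Delta(t)=-G_t(0),\qquad D(\theta)=\lim_{t\to\infty}t^{-1}[Z_t]_\theta-\lambda.$$
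For $0\le\theta\le1$, Jensen's inequality and (Z1) show that $[Z_t]_\theta$ is superadditive in $t$ and that
$$G_t(\theta)\le[Z_t]_\theta-\lambda t\le tD(\theta).\tag{2.3}$$
The function $D$ is convex and nondecreasing, $D(0)=0$, and $\theta D(\theta)=\Lambda(\theta)-\lambda\theta$. In particular $\Delta\ge0$. For $t\ge1$ define
$$\sigma_0(t)=\min\{y\ge2:\ tD(1/y)\le y\},\qquad \sigma(t)=\max_{1\le s\le t}\sigma_0(s)(t/s)^{1/4},\qquad L(t)=\sqrt{t\sigma(t)}.$$
Since $D(\theta)/\theta$ is nondecreasing, $\sigma_0(t)\le\sigma_0(mt)\le\sqrt m\,\sigma_0(t)$ for real $m\ge1$. Hence
$$m^{1/4}\le\sigma(mt)/\sigma(t)\le m^{1/2}.\tag{2.4}$$

**Lemma 2.1.** *Let $0\le\theta\le1$, $0<s\le t$ and $w\ge\sqrt s$. If $\nu$ is a probability measure on a product of two cubes of side $w$, then*
$$\Big[\int Z(0,x;t,y)\,\nu(dx,dy)\Big]_\theta\le\lambda t+G_{t+2s}(\theta)+2\Delta(s)+Cw^2/s.$$

*Proof.* Let $q$ be the joint density, at times $0$ and $t$, of the bridge from $(-s,0)$ to $(t+s,0)$. Decompose $Z(-s,0;t+s,0)$ by (2.2). Apply Jensen's inequality to the two outer factors, conditionally on the middle one. This gives
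$$\Big[\int Z(0,x;t,y)\,q(x,y)\,dx\,dy\Big]_\theta\le\lambda t+G_{t+2s}(\theta)+2\Delta(s).\tag{2.5}$$
By stationarity we may center both cubes at $0$. Let $U$ be uniform on $[-w,w]^{2d}$. By stationarity and concavity, replacing $\nu$ by $\nu*U$ can only increase the left-hand side of the lemma. The density of $\nu*U$ is at most $e^{Cw^2/s}q$, so (2.5) applies. ∎

Such a bound adds up over $n$ consecutive time intervals when $\nu$ is a probability measure on a product of $n+1$ cubes. To see this, condition on the first $n-1$ intervals and use induction.

**Proposition 2.2.** *Let $t\ge1$, let $Z$ be $Z_t$ or $Z(0,0;t,0)$, and let $\mathbf P$ be the corresponding averaged polymer law. Then*
$$\mathbb E\exp\{|\log Z-\lambda t|/\sigma(t)\}\le C,\tag{2.6}$$
$$\mathbf P\big\{|B_s-B_{s'}|> R\sqrt{\sigma(t)|s-s'|}\big\}\le Ce^{-cR^2},\qquad \mathbf P\Big\{\max_{s\le t}|B_s|\ge RL(t)\Big\}\le Ce^{-cR^2}.\tag{2.7}$$

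*Proof.* Let $K=2^{12}$, $s=t/K$ and $0<\theta\le1$. Tile $\mathbb R^d$ by cubes of side $\sqrt{s/\theta}$. Split $Z_{n(t-2s)}$ according to the cubes visited at the multiples of $t-2s$. The Wiener probabilities $P$ of these sequences of cubes satisfy $\sum P^\theta\le C^n$. Since $z^\theta$ is subadditive, Lemma 2.1 gives, as $n\to\infty$,
$$\tfrac t2D(\theta)\le G_t(\theta)+2\Delta(t/K)+C/\theta.\tag{2.8}$$

Take $\theta=1/(2\sigma(t))$. By (2.3), $G_t(2\theta)\le\sigma(t)$. By (Z3), $G_t(0)\ge2G_t(\theta)-G_t(2\theta)$. Therefore
$$\Delta(t)\le4\Delta(t/K)+C\sigma(t).$$
Now $\Delta$ is bounded on $[1,K]$, and $\sigma(t/K)\le\sigma(t)/8$ for $t\ge K$. Induction yields $\Delta(t)\le C\sigma(t)$. Together with (2.3) and the convexity bound $[Z]_{-2\theta}\ge2[Z]_0-[Z]_{2\theta}$, this proves (2.6).

Let $\mu$ be the quenched polymer measure and let $l$ be as in (Z2). Bounding $1_{\{l\ge z\}}$ by $e^{z(l-z)/v}$ gives
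$$\mu\{l\ge z\}\le e^{-z^2/2v}Z'/Z,\qquad Z'\overset d=Z,\quad z>0.\tag{2.9}$$
Raise this to the power $\theta$ and use Cauchy–Schwarz and (2.6). We get $\mathbf P\{l\ge z\}\le Ce^{-z^2/(4v\sigma(t))}$. This is the first bound in (2.7), and chaining gives the second. ∎

**Lemma 2.3.** *For $t\ge1$ and $r>0$,*
$$\operatorname{Var}\log Z_t\ge c\,t\,r^{-\alpha}\,\mathbf P_t\Big\{\max_{s\le t}|B_s|\le r\Big\}^2.\tag{2.10}$$
*Consequently $tL(t)^{-\alpha}\le C\sigma(t)^2$, that is, $\sigma(t)\ge ct^\chi$.*

*Proof.* The variable $\int_0^tV_{r,\infty}(s,0)\,ds$ has variance at most $Ctr^{-\alpha}$. By integration by parts, its covariance with $\log Z_t$ is $\mathbf E_t\int_0^t\gamma_{r,\infty}(B_s)\,ds$. Cauchy–Schwarz and (2.1) give (2.10). Now take $r=CL(t)$ and use Proposition 2.2. ∎

### 2.2. The cost of confinement

Call $t$ a *record* if $\sigma_0(t)=\sigma(t)$, and *good* if $\sigma_0(t)\ge\sigma(t)/2$. Two observations follow from the definitions. If $t$ is a record, all of $[t,2t]$ is good. If $\sigma(t_2)/\sigma(t_1)>(t_2/t_1)^{1/4}$, then $(t_1,t_2]$ contains a record.

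**Lemma 2.4.** *There is $c_0>0$ such that for every sufficiently large good $t$, and every probability measure $\nu$ on a product of two balls of radius $c_0L(t)$,*
$$\Big[\int Z(0,x;t,y)\,\nu(dx,dy)\Big]_{c_0/\sigma(t)}\le\lambda t-c_0\sigma(t).$$

*Proof.* We first show that
$$\Delta(t)\ge c\,\sigma(t)\qquad\text{if $t$ is large and }\sigma_0(t)\ge\sigma(t)/4.\tag{2.11}$$
Write $\sigma=\sigma(t)$, $L=L(t)$ and $X^y=\log Z(0,y;t,y)-\lambda t$.

*Step 1: $X^0$ fluctuates on the scale $\sigma$.* For $A\ge4$, convexity of $D$ gives $tD(A/\sigma)\ge A\sigma/16$. By (2.8) we can fix $A$ so that $G_t(A/\sigma)\ge\sigma$. Since $\sigma(t/(2A)^4)\le\sigma/(2A)$, we also have $G_t(2A/\sigma)\le tD(2A/\sigma)\le C\sigma$. The Paley–Zygmund inequality gives $\mathbb P\{X^0\ge\sigma/2\}\ge c$.

On the other hand, $\mathbb EX^0\le0$ and (2.6) give $\mathbb P\{X^0\le\sigma/4\}\ge c$. With $\Phi(z)=\min(z_+,\sigma)$, it follows that $\operatorname{Var}\Phi(X^0)\ge c\sigma^2$.

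*Step 2: decorrelation.* Let $|y|=3RL$. Restrict the two bridges to stay within $RL$ of $0$ and of $y$, respectively. By (2.7), this changes $\Phi(X^0)$ and $\Phi(X^y)$ by at most $1+C\sigma e^{-cR^2}$ in $L^2$. By Gaussian interpolation, the restricted variables have covariance at most $t(RL)^{-\alpha}$, which is at most $CR^{-\alpha}\sigma^2$ by Lemma 2.3. For a large constant $R$ we conclude that $\mathbb E|X^y-X^0|\ge c\sigma$.

*Step 3: choosing the better of two routes.* Use (2.5) with $\theta=0$ and $s=t$. For $z\in\mathbb R^{2d}$ and $e=(y',y')$, write
$$\int qZ=\int q(z)\,\frac12\Big(Z(z)+\frac{q(z+e)}{q(z)}Z(z+e)\Big)dz.$$
Jensen's inequality with respect to $q$ gives
$$\mathbb E\max(X^0,X^{y'})\le2\Delta(t)+C(1+|y'|^2/t).$$
Hence $\mathbb E|X^{y'}-X^0|\le6\Delta(t)+C(1+|y'|^2/t)$. Take $y'=y/n$ and use the triangle inequality. Then $c\sigma\le Cn(\Delta(t)+1)+CR^2\sigma/n$, and a large constant $n$ proves (2.11).

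Now let $t$ be good and $s=\kappa t$ with $0<\kappa\le1$. Then (2.11) applies at time $t+2s$. By convexity and (2.3), $G_{t+2s}(c_0/\sigma)\le-c\sigma$ when $c_0$ is small. Apply Lemma 2.1 with $w=L(s)\ge\kappa^{3/4}L$. The remaining terms are at most $C\sigma(s)\le C\kappa^{1/4}\sigma$. Choosing $\kappa$, and then $c_0$, small finishes the proof. ∎

## 3. Upper bounds

All upper bounds will follow from the next statement.

**Proposition 3.1.** *If $\beta>1/3$ and $\beta\ge\chi$, then $\sup_{t\ge1}\sigma(t)/t^\beta<\infty$.*

Throughout this section we suppose that the supremum is infinite and seek a contradiction.

### 3.1. A zero-temperature limit

Consider continuous random fields $\mathcal A(s,\cdot\,;t,\cdot)$ on $\mathbb R^{2d}$, indexed by dyadic $0\le s<t\le1$. Put
$$\mathcal L(s,x;t,y)=\mathcal A(s,x;t,y)-\frac{|x-y|^2}{2(t-s)},$$
and suppose that
$$\mathcal L(s,x;t,y)=\max_z\{\mathcal L(s,x;r,z)+\mathcal L(r,z;t,y)\},\qquad s<r<t.\tag{3.1}$$

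The *length* $\mathcal L(g)$ of a continuous path $g$ is the decreasing limit of the sums of $\mathcal L$ along $g$ over the dyadic partitions. A *geodesic* maximizes length between its endpoints. A *free geodesic* maximizes length from a given point to time $1$. We write $\pi$ for the free geodesic from $(0,0)$.

For a compact set $\mathcal P$ of paths and a continuous function $\kappa$ on it, set
$$M_{\mathcal P}(\kappa)=\sup_{g\in\mathcal P}\{\mathcal L(g)+\kappa(g)\}.$$
Two sets of paths are *separated* if $|g_r-g'_r|$ is bounded away from zero, over $g$ in one set, $g'$ in the other, and all common times $r$.

**Lemma 3.2.** *For each $N=2^n$ there are fields satisfying (3.1), a function $\omega$, and a set $\mathcal G$ of powers of two, with the following properties. Here $\ell(\tau)=\sqrt{\tau\omega(\tau)}$, and the constants do not depend on $N$.*

**(L1)** *$\omega(1)=1$, $\omega$ satisfies (2.4), and $\omega(1/N)\le N^{-\beta}$. For each $\varepsilon>0$ and all large $N$, the set $\mathcal G$ meets every interval $[\tau,\tau N^\varepsilon]\subset[1/N,1]$.*

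**(L2)** *Each field $\mathcal A(s,\cdot\,;t,\cdot)$ is stationary. The families of fields belonging to nonoverlapping time intervals are independent.*

**(L3)** *There is a random variable $\Xi$ with $\mathbb P\{\Xi>z\}\le Ce^{-z}$ such that, for all arguments,*
$$|\mathcal A(s,x;t,y)|\le C\omega(t-s)\Big(\Xi+\log\frac{2+|x|+|y|}{t-s}\Big).$$

**(L4)** *For $\tau\in\mathcal G$,*
$$\mathbb E\exp\Big\{\frac{c_0}{\omega(\tau)}\max_{|x|,|y|\le c_0\ell(\tau)}\mathcal A(0,x;\tau,y)\Big\}\le e^{-c_0^2},$$
*and the same holds on every other time interval of length $\tau$.*

**(L5)** *If $\mathcal P$ and $\mathcal P'$ are separated, then $M_{\mathcal P}(\cdot)$ and $M_{\mathcal P'}(\cdot)$ are independent. If a Borel set $E$ of paths is separated from $\mathcal P$, then*
$$\mathbb P\{\pi\in E,\ M_{\mathcal P}(\kappa)\ge z\}\le\mathbb P\{\pi\in E\}\,\mathbb P\{M_{\mathcal P}(\kappa)\ge z\}.$$

The existence and almost sure uniqueness of $\pi$ follow from (L2) and (L3) alone; see (3.4) and Lemma 3.3.

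*Proof. Choice of scales.* Let $\varphi(j)=\log_2\sigma(2^j)$ and
$$f(n)=\lim_{A\to\infty}\ \sup\{\varphi(j+n)-\varphi(j):\ \varphi(j)-\beta j\ge A\}.$$
The increments of $\varphi$ are bounded, so $f$ is subadditive. Taking $j+n$ to be a point where $\varphi(i)-\beta i$ reaches a new maximum shows that $f(n)\ge\beta n$. Hence $f(n)=\beta'n+o(n)$ for some $\beta'\ge\beta$.

Fix $n$. Let $T=2^{j+n}\to\infty$ along a sequence that attains $f(n)$ and has $\sigma(T)/T^\beta\to\infty$. Along a subsequence, $\sigma(\tau T)/\sigma(T)$ converges to a function $\omega(\tau)$. We may also assume that the set $\mathcal G$ of powers of two $\tau\in[1/N,1]$ for which $\tau T$ is good does not depend on $T$.

In the limit, the increment of $\varphi$ over a subinterval $[j+i,j+i+m]$ of $[j,j+n]$ is at least
$$f(n)-f(i)-f(n-i-m)=\beta'm-o(n).$$
This exceeds $m/4$ if $m\ge\varepsilon n/2$ and $n$ is large. The corresponding range of times therefore contains a record, and (L1) follows.

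*Removal of the long-range part.* Define $r$ by $r^{2+\alpha}=T^2/\sigma(T)$. Then
$$\big(r/L(T)\big)^{2+\alpha}=\big(T^\chi/\sigma(T)\big)^{(4+\alpha)/2}\longrightarrow0.\tag{3.2}$$
This is the only place where $\beta\ge\chi$ is used. Let $\widetilde Z$ denote partition functions in the potential $V_{0,r}$, and put $\widetilde\lambda=\lambda+\gamma_{r,\infty}(0)/2$. Jensen's inequality, conditionally on $V_{0,r}$, gives
$$[\widetilde Z(\nu)]_\theta-\widetilde\lambda t\le[Z(\nu)]_\theta-\lambda t,\qquad\theta\ge0.\tag{3.3}$$

For a bound in the other direction, let $\nu$ be Wiener measure or a bridge law. Interpolate through the potentials $V_{0,r}+\sqrt v\,V_{r,\infty}$, $0\le v\le1$. If $B,B'$ are independent samples from the same quenched polymer measure, then
$$\frac d{dv}\mathbb E\log Z(\nu)=-\frac12\,\mathbf E\int_0^t\gamma_{r,\infty}(B_s-B'_s)\,ds.$$
By (Z2), $\mathbb E\log Z(e^{zl}\nu)=\mathbb E\log Z(\nu)+z^2\operatorname{Var}_\nu(l)/2$. Differentiating twice in $z$ gives $\mathbf E|B_s-B'_s|^2\le Ct$. Hence (2.1) yields
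$$[\widetilde Z(\nu)]_0-\widetilde\lambda t\ge[Z(\nu)]_0-\lambda t-Cr^{-2-\alpha}t^2.$$
For $1\le t\le3T$, the last term is $C\sigma(T)(t/T)^2\le C\sigma(t)$. By (3.3), (Z3) and (2.9), Proposition 2.2 therefore holds for $\widetilde Z$ and $\widetilde\lambda$ on this range of times, with the same $\sigma$.

*Passage to the limit.* Let
$$\mathcal A_T(s,x;t,y)=\frac{\log\widetilde Z\big(Ts,L(T)x;Tt,L(T)y\big)-\widetilde\lambda T(t-s)}{\sigma(T)}.$$
Section A.2 shows that these fields are tight and that every limit point satisfies (3.1) and (L2)–(L5). ∎

We next record the regularity of geodesics. Let $I\subset I'$ be subintervals of a geodesic with a common endpoint and $|I'|\le2|I|$. Let $v_I,v_{I'}$ be the mean velocities over them. By (3.1), $|I|\,|v_I-v_{I'}|^2/2$ is at most a sum of three values of $|\mathcal A|$. Sum over doubling intervals, using (L3) and (2.4). For a geodesic with endpoints in the ball of radius $R\ge2$ and mean velocity $v$, we get
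$$|g_{r+\tau}-g_r|\le\tau|v|+C\ell(\tau)\big(\Xi+\log(R/\tau)\big)^{1/2}.\tag{3.4}$$
For a free geodesic the term $\tau|v|$ can be dropped, by comparison with the geodesic that returns to the starting position. The same estimate gives the existence of geodesics, by compactness.

From now on $N\to\infty$. Put
$$\rho=\ell(1/N)\log^3N,\qquad \Gamma=\omega(1/N)\log^7N,\qquad \Omega_0=\{\Xi\le\log^2N\}.$$
A *test geodesic* is a geodesic from $(0,0)$ to a point $(s,y)$ with $s\in N^{-1}\mathbb Z\cap(0,1)$ and $|y-\pi_s|<\rho$.

On $\Omega_0$, (3.4) has the following consequences for intervals of length $\tau\ge1/N$.

- A free geodesic started in the ball of radius $N$ oscillates by at most $\ell(\tau)\log^2N$.
- A test geodesic oscillates by at most $\ell(\tau)\log^4N$.
- All these paths lie in the compact set $\mathcal K$ of paths that are bounded by $2N$ and have $\frac12$-Hölder constant at most $N$.

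Call a quantity *negligible* if it is smaller than every power of $1/N$. The bounds (3.4) are polynomial in $\Xi$, so $\Omega_0^c$ makes a negligible contribution to every expectation below.

### 3.2. Counting close encounters

Let $I_1,\dots,I_k$ be nonoverlapping intervals with dyadic endpoints, and let $e_1,\dots,e_k$ be coordinate vectors. Write $p_i(g)$ for the increment of $g\cdot e_i$ over $I_i$. For $\Gamma'\ge0$, let $K\subset\mathbb R^k$ be the convex hull of the vectors $p(g)$, over all paths $g$ on $[0,1]$ from the origin whose length is within $\Gamma'$ of the maximum.

**Lemma 3.3.** *For every closed axis-parallel cube $Q$ of side $w$,*
$$\mathbb P\{Q\subset K\}\le\prod_{i=1}^k\frac{8\Gamma'|I_i|}{w^2}.$$

*Proof.* Define $K(v)$ in the same way for the functional $\mathcal L(g)+v\cdot p(g)$. Shear the paths with velocity $v_ie_i$ on $I_i$. By (3.1) and (L2), $K(v)$ has the law of $K+(|I_i|v_i)_i$.

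Write $Q=q+[0,w]^k$ and $Q'=q+[w/2,w]^k$. Whenever $0\le v_i\le w/(2|I_i|)$ for all $i$,
$$\mathbb P\{Q\subset K\}\le\mathbb P\{Q'\subset K(v)\}.$$
If $p\in K(v)$ and $p'\in K(v')$, adding the two near-optimality inequalities gives $(v'-v)\cdot(p-p')\le2\Gamma'$. Hence the set $\{v:Q'\subset K(v)\}$ has width at most $4\Gamma'/w$ in each coordinate. Averaging over $v$ completes the proof. ∎

Taking $k=1$ and $\Gamma'=0$ shows that $\pi$ is almost surely unique.

**Lemma 3.4.** *Fix $\varepsilon>0$. Outside an event of negligible probability, the following holds for every interval $J$ with endpoints in $N^{-1}\mathbb Z$ whose length $\tau\ge N^{2\varepsilon-1}$ is a power of two. Each test geodesic $g$ that is defined on $J$ and avoids $\pi$ there satisfies*
$$|g_r-\pi_r|\ge\ell(\tau)N^{-2\varepsilon}$$
*for some $r$ in a deterministic set of at most $2N^{2\varepsilon}$ dyadic points of $J$.*

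*Proof.* By (L1), we can divide $J$ into $m\in[N^\varepsilon,N^{2\varepsilon}]$ intervals of length $\tau'\in\mathcal G$. Let $r_0,\dots,r_m$ be the division points, and put
$$\kappa(g)=\sum_i|g_{r_i}-g_{r_{i-1}}|^2/(2\tau').$$
For deterministic points $z_0,\dots,z_m$, properties (L2) and (L4) give
$$\mathbb P\Big\{\sup\{\mathcal L(g)+\kappa(g):\ |g_{r_i}-z_i|\le c_0\ell(\tau')\text{ for all }i\}\ge-\tfrac{c_0}2m\,\omega(\tau')\Big\}\le e^{-c_0^2m/2},\tag{3.5}$$
where the supremum is over paths on $J$.

For a geodesic on $J$, the sum $\mathcal L(g)+\kappa(g)$ is at least the value of $\mathcal A$ between its endpoints. If the geodesic lies in $\mathcal K$, then on $\Omega_0$,
$$\mathcal L(g)+\kappa(g)\ge-\omega(\tau)\log^3N\ge-\sqrt m\,\omega(\tau')\log^3N\ge-\tfrac{c_0}2m\,\omega(\tau').\tag{3.6}$$

Partition path space into countably many Borel sets $E$ of diameter at most $\eta$, and pick $\bar g\in E$. Let $\mathcal P_E$ consist of the paths on $J$ in $\mathcal K$ such that $|g-\bar g|\ge2\eta$ throughout $J$ and $|g_{r_i}-\bar g_{r_i}|\le c_0\ell(\tau')$ for all $i$. This set is separated from $E$. By (L5) and (3.5),
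$$\sum_E\mathbb P\Big\{\pi\in E,\ M_{\mathcal P_E}(\kappa)\ge-\tfrac{c_0}2m\,\omega(\tau')\Big\}\le e^{-c_0^2m/2}.$$

Suppose that, on $\Omega_0$, a test geodesic avoids $\pi$ on $J$ and violates the conclusion at every $r_i$. Since $\ell(\tau)N^{-2\varepsilon}\le c_0\ell(\tau')/2$, for all small $\eta$ it belongs to $\mathcal P_E$ for the set $E$ containing $\pi$. It also satisfies (3.6). Let $\eta\to0$, and sum over the at most $N^2$ intervals $J$. ∎

Fix a small $\delta>0$. Let $h$ be the power of two in $[N^{-\delta},2N^{-\delta})$, and let $a\in N^{-1}\mathbb Z\cap[0,1-h]$. Call $s\ge a+h$ an *encounter* if some test geodesic $g$ ending at time $s$ has $g_a\ne\pi_a$. Let $\mathcal S\subset N^{-1}\mathbb Z$ be the set of encounters.

**Lemma 3.5.** *For large $N$, uniformly in $a$, we have $\mathbb E|\mathcal S|\le N^{6\delta}\omega(1/N)$.*

*Proof.* Let $k=\lceil20/\delta\rceil$, and let $\varepsilon>0$ be small in terms of $\delta$. We work on $\Omega_0$ and on the event of Lemma 3.4.

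Let $g$ witness an encounter at time $s$. Then $g$ avoids $\pi$ on $[a,s]$. Otherwise, exchanging their initial segments at a common point would produce a second free geodesic.

Extend $g$ by a geodesic to $(s+1/N,\pi_{s+1/N})$, and then along $\pi$. The length of $g$ up to time $s$ is at least the length obtained by following $\pi$ until $s-1/N$ and then going to $g_s$. So the extended path falls short of $\pi$ by at most four values of $|\mathcal L|$ over intervals of length $1/N$. Each is at most $C\omega(1/N)\log^6N$. Thus the extended path is within $\Gamma$ of optimal.

*The probability of an encounter.* Suppose $\mathcal S\ne\emptyset$, and apply Lemma 3.4 on $[a,a+h]$. At one of at most $2N^{2\varepsilon}$ times $r$, two paths that are within $\Gamma$ of optimal lie at distance at least $hN^{-2\varepsilon}$. In some coordinate they enclose an interval of the grid of mesh $w=hN^{-3\varepsilon}$ inside $[-N^\varepsilon,N^\varepsilon]$. Lemma 3.3 with $I_1=[0,r]$ gives
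$$\mathbb P\{\mathcal S\ne\emptyset\}\le N^{C\varepsilon}h^{-3}\Gamma\le N^{3\delta+C\varepsilon}\omega(1/N).\tag{3.7}$$

*The probability of many encounters.* Suppose $|\mathcal S|\ge N^{2\delta}$. Choose powers of two $\tau_0<\dots<\tau_q=1$ with $\tau_0\in[N^{\delta-1},2N^{\delta-1})$, successive ratios at most $N^\varepsilon$, and $q\le3/\varepsilon$.

The set $\mathcal S$ meets at least $N^\delta/2$ dyadic intervals of length $\tau_0$. Hence, for some $j$, a dyadic interval of length $\tau_{j+1}$ contains $2k+2$ dyadic intervals of length $\tau=\tau_j$ that meet $\mathcal S$. Discard the first two and keep every second one. We obtain encounters
$$s_i\in[n_i\tau,(n_i+1)\tau),\quad 1\le i\le k,\qquad n_{i+1}\ge n_i+2,\qquad (n_1-1)\tau\ge a.$$

Let $g^i$ be the extended witnesses. By Lemma 3.4, there are $r_i\in[(n_i-1)\tau,n_i\tau]$ and coordinate vectors $e_i$ with
$$|(g^i_{r_i}-\pi_{r_i})\cdot e_i|\ge c\,\ell(\tau)N^{-2\varepsilon}.$$
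Take $I_i=[r_i,(n_i+1)\tau]$. Altogether there are at most $N^{1+Ck\varepsilon}$ possible families $(I_i,e_i)_{i\le k}$.

The path $g^i$ equals $\pi$ from time $(n_i+1)\tau$ on. So the matrix $\big(p_j(g^i)-p_j(\pi)\big)_{i,j}$ is triangular, and its diagonal entries are at least $c\,\ell(\tau)N^{-2\varepsilon}$ in absolute value. The simplex with vertices $p(\pi),p(g^1),\dots,p(g^k)$ therefore has volume at least $(c\,\ell(\tau)N^{-2\varepsilon})^k/k!$. It lies in $K$, and in the ball of radius $\ell(\tau)N^\varepsilon$ about the origin.

Consequently, the simplex contains one of at most $N^{6k^2\varepsilon}$ grid cubes of side $w=\ell(\tau)N^{-4k\varepsilon}$. By (2.4),
$$\frac{\Gamma\tau}{\ell(\tau)^2}=\frac{\omega(1/N)}{\omega(\tau)}\log^7N\le N^{-\delta/4}\log^7N.$$
Lemma 3.3 now gives, for small $\varepsilon$,
$$\mathbb P\{|\mathcal S|\ge N^{2\delta}\}\le N^{1-k\delta/4+Ck^2\varepsilon}\le N^{-3}.$$
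Since $|\mathcal S|\le N$ and $\omega(1/N)\ge N^{-1/2}$, this and (3.7) prove the lemma. ∎

### 3.3. The optimal path is almost a martingale

Fix a coordinate vector $e$, and extend paths as constants after time $1$. For $s\in N^{-1}\mathbb Z\cap[a+h,1)$, set
$$b_s(g)=\big(2g_{s+1/N}-g_s-g_{s+2/N}\big)\cdot e.$$

**Lemma 3.6.** *Uniformly in $z\in\mathbb R$, $a$ and $s$, and up to a negligible error,*
$$\big|\mathbb E\big[1_{\{\pi_a\cdot e\ge z\}}\,b_s(\pi)\big]\big|\le C\rho\,\mathbb P\{s\in\mathcal S\}.$$

*Proof.* Let $\mathcal F$ be generated by the fields outside the slab $[s,s+2/N]$. Let $A$ be the set of $y$ such that some geodesic $g$ from $(0,0)$ to $(s,y)$ has $g_a\cdot e\ge z$. Among the points $|y|\le N$, let $A_+$ consist of those whose open $\rho$-ball lies in $A$, and $A_-$ of those whose open $\rho$-ball avoids $A$. These two sets are compact, $\mathcal F$-measurable, and at distance at least $\rho$.

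Let $M_\pm$ be the maximal length of a path on $[0,1]$ from the origin with $g_s\in A_\pm$, where $\max\emptyset=-\infty$. When $A_+\ne\emptyset$, consider
$$M_+(v)=\max_{g_0=0,\ g_s\in A_+}\{\mathcal L(g)+Nv\,b_s(g)\}-c_sNv^2,$$
where $c_s=1$, except that $c_s=1/2$ for $s=1-1/N$.

Shift the position at time $s+1/N$ by $ve$. By (3.1) and (L2), the process $M_+(\cdot)$ is stationary given $\mathcal F$. It is also a convex function minus a quadratic, so it is almost surely differentiable at $0$. Write $M_+'(0)=Nb_+$, so that $b_+$ is the value of $b_s$ at a maximizer. Differentiating the constant $\mathbb E[\Psi(M_+(v))\mid\mathcal F]$, for smooth bounded $\Psi$ with bounded derivative, gives
$$\mathbb E[b_+\mid\mathcal F,M_+]=0.\tag{3.8}$$
Set $b_+=0$ if $A_+$ is empty.

Now restrict the maximizations to paths that, during the slab, lie in $\mathcal K$ and stay within $\rho/3$ of $g_s$. On $\Omega_0$ this changes none of $M_+$, $b_+$ and $M_-$, because the maximizers are free geodesics after time $s$. The two restricted families are separated during the slab. By (L5), the restricted versions of $(M_+,b_+)$ and $M_-$ are independent given $\mathcal F$. Together with (3.8), this shows that $\mathbb E[1_{\{M_+>M_-\}}b_+]$ is negligible.

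Finally, suppose that $\Omega_0$ holds and $s\notin\mathcal S$. Then $\pi_s\in A_+$ if $\pi_a\cdot e\ge z$, and $\pi_s\in A_-$ otherwise. By the uniqueness of $\pi$,
$$1_{\{\pi_a\cdot e\ge z\}}\,b_s(\pi)=1_{\{M_+>M_-\}}\,b_+.$$
On the rest of $\Omega_0$, both sides are at most $\rho$ in absolute value. ∎

*Proof of Proposition 3.1.* Take $\delta$ small, with $\delta\le(3\beta-1)/16$. Integrate the bound of Lemma 3.6 over $|z|\le\log^2N$, and use its case $z=-\log^2N$ to handle the constant term. Up to a negligible error,
$$|\mathbb E[(\pi_a\cdot e)\,b_s(\pi)]|\le C\rho\log^2N\ \mathbb P\{s\in\mathcal S\}.$$
Each increment $(\pi_{s+1/N}-\pi_s)\cdot e$ equals $\sum_{s'\ge s}b_{s'}(\pi)$. By Lemma 3.5 and (L1), for $t\in N^{-1}\mathbb Z\cap[a+h,1]$,
$$\big|\mathbb E[\pi_a\cdot(\pi_t-\pi_{a+h})]\big|\le N^{1+7\delta}\,\ell(1/N)\,\omega(1/N)\le N^{7\delta-(3\beta-1)/2}\le h.\tag{3.9}$$
This is where $\beta>1/3$ enters.

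On $\Omega_0$, the oscillation of $\pi$ over an interval of length $h$ is at most $h^{1/2}\log^2N$. So for all $a<t$ in $N^{-1}\mathbb Z\cap[0,1]$,
$$\big|\mathbb E[\pi_a\cdot(\pi_t-\pi_a)]\big|\le Ch^{1/2}\log^4N.$$
Let $h'\asymp h^{1/4}$ be a power of two. Expanding $|\pi_t|^2$ in steps of length $h'$ gives
$$\mathbb E|\pi_t|^2\le\frac C{h'}\big(h'\omega(h')+h^{1/2}\big)\log^4N\le N^{-\delta/17},\qquad t\in h'\mathbb Z\cap[0,1].$$

Put $\varepsilon=\delta/100$, and choose $m\in[N^\varepsilon,N^{2\varepsilon}]$ with $1/m\in\mathcal G$. Since $\ell(1/m)\ge m^{-3/4}$, Chebyshev's inequality shows that, with probability tending to one,
$$|\pi_{i/m}|\le c_0\,\ell(1/m)\qquad\text{for all }0\le i\le m.$$
But (3.5) and (3.6), with $J=[0,1]$ and $z_i=0$, show that this event has negligible probability. This is the desired contradiction. ∎

## 4. Lower bounds

Lemma 2.3 gives $\sigma(t)\ge ct^\chi$ in every dimension. On the line there is a second bound.

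**Lemma 4.1.** *If $d=1$, then $\sigma(t)\ge t^{1/3-o(1)}$.*

*Proof.* Fix a small $\varepsilon>0$ and let $R=t^{2/3}$. Let $W$ be a Brownian bridge on $[0,R]$, independent of $V$, minus its spatial mean and extended periodically. It is stationary, and its covariance $k$ satisfies $-2k'(y)\ge1-2y/R$ for almost every $y>0$.

Let $F(x)$ be the logarithm of the partition function for paths started at $x$, with terminal weight $e^{W(B_t)}$. For now we use the smooth potential $V_{a,\infty}$. Its covariance $\gamma=\gamma_{a,\infty}$ is nonincreasing on $[0,\infty)$.

*Step 1: an identity.* For $x>0$, let $B^x,B^0$ be independent samples from the two polymer measures in the same environment. Put $Y=B^x-B^0$, and let $\zeta$ be the first zero of $Y$. If $W$ is mollified, $F'(x)$ is the polymer average of $\int_0^t\partial_xV_{a,\infty}(s,B^x_s)\,ds+W'(B^x_t)$.

Integrate by parts in $\mathbb E[F(0)F'(x)]$. Since $\gamma'$ and $k'$ are odd, only the derivative of $F(0)$ contributes. Removing the mollification, we obtain, in integrated form,
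$$\frac d{dx}\mathbb E\big(F(x)-F(0)\big)^2=-2\,\mathbf E\Big[\int_0^t\gamma'(Y_s)\,ds+k'(Y_t)\Big].$$
Exchanging the two paths after $\zeta$ preserves their joint law and changes the sign of $Y$. So nothing is contributed after $\zeta$. For the same reason, and by stationarity, $\mathbf E[Y_t;\zeta>t]=\mathbf EY_t=x$. Therefore
$$\frac d{dx}\mathbb E\big(F(x)-F(0)\big)^2\ge2\,\mathbf E\int_0^{\zeta\wedge t}|\gamma'(Y_s)|\,ds+\mathbf P\{\zeta>t\}-\frac{2x}R.\tag{4.1}$$

*Step 2: the paths just before they meet.* Consider a slab of length $3$, and condition on $W$ and on the potential outside the slab. The polymer probability of an event $E$ concerning the slab then has the form $\int Z_E\,d\nu\big/\int Z\,d\nu$. Here $\nu$ is a fixed probability measure on the two endpoints, and $Z_E$ is the bridge partition function restricted to $E$. By Cauchy–Schwarz and Lemma A.1, the mean of this ratio is at most $C\int P(E)^{1/2}d\nu$, where $P$ is the bridge law.

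Hence, outside an event of probability $O(t^{-1})$, each path stays within $t^\varepsilon$ of its chord on every slab $[j,j+3]$, $j\in\mathbb Z$, and on $[t-3,t]$. The same estimate gives $|B_t-B_{t-3}|\le t^\varepsilon$, because $|W(y)-W(y')|\le(1+|y-y'|)\log t$ for all $y,y'$ outside an event of probability $O(t^{-1})$.

Extend the paths as constants after time $t$. They are then within $Ct^\varepsilon$ of an affine function on every $[j,j+3]$. The same is true of the exchanged paths, and hence of $Y_s1_{\{s\le\zeta\}}$. If $\zeta\le t$, the latter function vanishes on $[\zeta,\zeta+1]$. It follows that $0\le Y\le Ct^\varepsilon$ on $[(\zeta-1)_+,\zeta]$. For $x\ge\sqrt t$ this also forces $\zeta\ge1$.

We have $|\gamma'(y)|\ge ct^{-2\varepsilon}$ for $a\le y\le Ct^\varepsilon$. By Lemma A.1, the expected time during which $|Y|\le a$ tends to zero as $a\to0$. So in this limit the right-hand side of (4.1) is at least $ct^{-2\varepsilon}-2x/R$ for $x\ge\sqrt t$. Integrating up to $x=Rt^{-4\varepsilon}$, we obtain for the potential $V$ that
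$$\|F(x)-F(0)\|_2\ge ct^{1/3-3\varepsilon}.\tag{4.2}$$

*Step 3: comparison with the heat flow.* Let $F_0=\log(p_t*e^W)$, where $p_t$ is the heat kernel. This function has period $R$ and satisfies $F_0''\ge-1/t$. Hence $|F_0'|\le R/t$, and $|F_0(x)-F_0(0)|\le t^{1/3-4\varepsilon}$.

Moreover, $F(x)-F_0(x)=\log\int Z(0,x;t,y)\,\nu(dy)$, where $\nu$ is the probability measure proportional to $p_t(y-x)e^{W(y)}dy$. By Jensen's inequality and (2.6), the negative part of $F(x)-F_0(x)-\lambda t$ has $L^2$ norm at most $C\sigma(t)$.

For the positive part, split the line into intervals $I$ of length $L(t)$, and let $\theta=1/\sigma(3t)$. By periodicity, $\nu\{|y-x|\ge z\}\le Ce^{-z^2/4t}$ for $z\ge CR$. Thus $\sum_I\nu(I)^\theta\le Ct$. Lemma 2.1 with $s=t$ gives
$$\mathbb Ee^{\theta(F(x)-F_0(x)-\lambda t)}\le Ct.$$
Altogether,
$$\|F(x)-F(0)\|_2\le t^{1/3-4\varepsilon}+C\sigma(t)\log t.$$
Comparing this with (4.2) proves the lemma. ∎

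*Proof of Theorem 1.1.* For $\alpha<1/2$ we have $\chi>1/3$. Proposition 3.1 with $\beta=\chi$ and Lemma 2.3 give $\sigma(t)\asymp t^\chi$, and so $L(t)\asymp t^\xi$.

Proposition 2.2 gives the exponential moment, the upper bound on the variance, and the first bound in (1.5). Inequality (2.10) with $r=Ct^\xi$ gives the lower bound on the variance. With $r=t^\xi/R$ it gives the second bound in (1.5).

Since $\chi>1/4$, every interval $[t/C,t]$ with $t$ large contains a record. Thus $\sigma_0(t)\asymp t^\chi$ as well. At $p=1/\sigma_0(t)$, the definition of $\sigma_0$ reads
$$\Lambda(p)-\lambda p=1/t.\tag{4.3}$$
As $\sigma_0$ is continuous, the last assertion follows. ∎

*Proof of Theorem 1.2.* Now $\chi\le1/3$, so Proposition 3.1 gives $\sigma(t)\le t^{1/3+o(1)}$ in every dimension. The upper bounds follow from Proposition 2.2 and the definition of $\sigma_0$.

Let $d=1$. By Lemma 4.1, $\sigma(t)=t^{1/3+o(1)}$. So for each $\varepsilon>0$ and all large $t$, the interval $[t^{1-2\varepsilon},t^{1-\varepsilon}]$ contains a record. Hence $\sigma_0(t)=t^{1/3+o(1)}$, and (4.3) gives the assertion about $\Lambda$.

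We can also write $t=m\tau$, where $\tau$ is good and $m\in[t^\varepsilon/2,t^{2\varepsilon}]$ is an integer. Let $Z^*$ be the part of $Z_t$ coming from paths with $|B_{i\tau}|\le c_0L(\tau)$ for all $i\le m$. Lemma 2.4, applied on $m$ consecutive intervals, gives
$$\log Z^*\le\lambda t-c_0m\,\sigma(\tau)/2$$
with probability at least $1-e^{-c_0^2m/2}$. Since $\sigma(t)\le\sqrt m\,\sigma(\tau)$, (2.6) shows that $Z^*/Z_t\to0$ in probability. Therefore
$$\mathbf E_t\max_{i\le m}|B_{i\tau}|\ge cL(\tau)\ge t^{2/3-C\varepsilon}.$$
This is the lower bound on the wandering. It also implies that $\mathbf E_tB_s^2\ge t^{4/3-C\varepsilon}$ for some $s\le t$.

Finally, by (2.9),
$$\mathbf P_t\{|B_s|\ge z\}\le2e^{-z^2/4t}+4\,\mathbb P\big\{|\log Z_t-\mathbb E\log Z_t|\ge z^2/8t\big\}.$$
Integrating in $z$ gives $\mathbf E_tB_s^2\le Ct\big(1+\sqrt{\operatorname{Var}\log Z_t}\big)$. Hence $\operatorname{Var}\log Z_t\ge t^{2/3-C\varepsilon}$. ∎

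## Appendix

### A.1. The partition function as a limit

**Lemma A.1.** *The following statements hold for the potentials $V_{a,r}$, uniformly in $0\le a<r\le\infty$. Let $\nu$ be Wiener measure or a bridge law over a fixed time interval.*

(i) *The limit defining $Z(\nu)$ exists in every $L^k$, also after $\nu$ is restricted to a Borel set.*

(ii) *$Z(\nu)$ has bounded moments of all real orders, and (Z3) holds.*

(iii) *There is $c>0$ such that, for all integers $t\ge1$ and $k\ge2$,*
$$\|\log Z(0,x;t,y)-\log Z(0,x';t,y')\|_k\le C_k\,t\,(|x-x'|+|y-y'|)^c.$$

*Proof.* Let $b$ be the difference of two independent $\nu$-paths. For $\alpha'<1$ and $A>0$, Khasminskii's lemma gives
$$\sup_f\,E\exp\Big\{A\int_0^t|b_s+f_s|^{-\alpha'}ds\Big\}<\infty,\tag{A.1}$$
where $f$ ranges over deterministic paths. For a bridge, treat the two halves separately, using absolute continuity.

As the cutoff decreases, the approximations of $Z(\nu)$ form a martingale. Their $k$th moments are averages of $\exp\sum_{i<j}\int\gamma_{a,r}(B^i_s-B^j_s)\,ds$, and these are bounded by (A.1). This proves (i).

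Theorem 1 of [7] states that if $F$ is a convex function of a finite Gaussian vector, with $\mathbb Ee^{\theta F}<\infty$ for all $\theta>0$, then $\theta\mapsto[e^F]_\theta$ is convex on $\mathbb R$. For $a>0$ it applies to approximations of $Z(\nu)$ by finite sums over paths. Convexity gives
$$[Z]_\theta\ge[Z]_1-(1-\theta)([Z]_2-[Z]_1),\qquad\theta<1.$$
This bounds the negative moments uniformly, so we can pass to the limit. This proves (ii).

For (iii), first take $t=1$, and let $Z,Z'$ be the two partition functions. By hypercontractivity, as in [17], $\|Z-Z'\|_k$ is at most the $L^2$ norm of the same difference with the covariance multiplied by $k-1$. The square of that norm is
$$2E\Big[e^{(k-1)\int\gamma_{a,r}(b_s)ds}-e^{(k-1)\int\gamma_{a,r}(b_s+f_s)ds}\Big],$$
where $f$ is affine with $|f|\le|x-x'|+|y-y'|$. For $0<\eta<1-\alpha$,
$$|\gamma_{a,r}(z+f)-\gamma_{a,r}(z)|\le C|f|^\eta\big(|z|^{-\alpha-\eta}+|z+f|^{-\alpha-\eta}\big).$$
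So (A.1) gives $\|Z-Z'\|_k\le C_k\|f\|_\infty^{\eta/2}$.

For general $t$, use (2.2) with unit intervals, and shift the arguments of one factor at a time by $f$. Given the other intervals, each step changes the logarithm by $\log\big(\int Z'd\nu'/\int Z\,d\nu'\big)$ for some probability measure $\nu'$. The case $t=1$ and the negative moments bound its $L^k$ norm by $C_k\|f\|_\infty^{\eta/2}$. ∎

### A.2. Compactness

We complete the proof of Lemma 3.2. Write $\sigma=\sigma(T)$ and $\omega_T(\tau)=\sigma(\tau T)/\sigma$. Define $\mathcal L_T$ from $\mathcal A_T$ as in Section 3.1. Times range over $T^{-1}\mathbb Z\cap[-1,2]$. Recall that $\sigma\ge T^{1/4}$.

*Step 1: microscopic regularity.* Put $R=T(2+|x|+|y|)$. Combine Lemma A.1(iii), Kolmogorov's criterion, stationarity and a union bound. With probability tending to one, every field $\sigma\mathcal A_T(s,\cdot\,;t,\cdot)$ varies by at most $1$ on the ball of radius $R^{-C}$ about each point $(x,y)$. Restricting the integral in (2.2) to such a ball gives
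$$\mathcal L_T(s,x;t,y)\ge\mathcal L_T(s,x;s',z)+\mathcal L_T(s',z;t,y)-C\sigma^{-1}\log(R+|z|).\tag{A.2}$$
Using (2.6) on a net of such balls, we also get $|\mathcal A_T|\le C\sigma^{-1}\log R$ whenever $t-s\le16/T$.

*Step 2: a uniform bound.* For $1\le2^j\le T$, consider the pairs of points of $2^{-j}\mathbb Z^{d+1}$ whose times differ by at most $16\cdot2^{-j}$. By (2.6) and a union bound, all these pairs satisfy
$$|\mathcal A_T|\le C\omega_T(2^{-j})\Big(\Xi_T+\log\big(2^j(2+|x|+|y|)\big)\Big),\qquad\text{where }\mathbb P\{\Xi_T>z\}\le Ce^{-z}.$$

Given $(s,x)$ and $(t,y)$, divide $[s,t]$ into intervals whose lengths decrease geometrically to $1/T$ toward both ends. Take the division times on the matching dyadic grids. At each of them, choose the grid point nearest to the straight segment. At level $j$ this costs extra kinetic energy $O(2^{-j})$. Then (A.2) bounds $\mathcal A_T(s,x;t,y)$ from below, and the contributions of the levels sum geometrically by (2.4).

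For an upper bound, prolong the segment at both ends to grid points at a level $j$ with $2^{-j}\asymp t-s$. Apply (A.2), and use the lower bound on the two added pieces. With probability tending to one, we obtain for all $0\le s<t\le1$ and all $x,y$,
$$|\mathcal A_T(s,x;t,y)|\le C\omega_T(t-s)\Big(\Xi_T+\log\frac{2+|x|+|y|}{t-s}\Big)+C\sigma^{-1}\log^2R.\tag{A.3}$$

*Step 3: tightness.* By (2.2), (A.2) and (A.3), $\mathcal L_T$ satisfies (3.1) up to an error that tends to zero in probability, uniformly on compact sets. Fix dyadic $s<t$ and a small dyadic $\tau$. On compact sets, $\mathcal L_T(s,\cdot\,;t,\cdot)$ is then within $O(\tau^{1/5})+o(1)$, in probability, of
$$\sup_{x',y'}\Big\{\mathcal L_T(s+\tau,x';t-\tau,y')-\frac{|x-x'|^2+|y-y'|^2}{2\tau}\Big\}.$$
By (A.3), the supremum can be restricted to a bounded set, so this function has Lipschitz constant $O(1/\tau)$. Thus the fields are tight for locally uniform convergence.

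Every limit point satisfies (3.1), (L2) and (L3). For (L4), apply Lemma 2.4 and (3.3) with $\nu$ uniform on the product of balls, and then use Laplace's principle and Fatou's lemma.

Let $\pi^T_s=B_{Ts}/L(T)$ be the polymer path in the potential $V_{0,r}$. By (2.7), $\pi^T$ is tight in $C([0,1];\mathbb R^d)$. By Laplace's principle, in any joint limit its position at each dyadic time is that of a free geodesic. Hence $\pi^T$ converges to $\pi$, jointly with the fields.

*Step 4: proof of (L5).* Let $\eta>0$ bound the separation from below. At the times $2^{-j}\mathbb Z$, round the paths of $\mathcal P$ to the spatial grid $2^{-6j}\mathbb Z^d$. This produces finitely many *edges* of duration $2^{-j}$. Let $M^j$ be $M_{\mathcal P}(\kappa)$ with the length replaced by the sum of $\mathcal L$ over these edges.

To bound the rounding error, alter a geodesic over time $2^{-6j}$ at each end, and use (L3) and (3.4). This shows that rounding changes each term by $o(2^{-j})$. The unrounded sums are continuous in the path and decrease in $j$. By compactness, $M^j\to M_{\mathcal P}(\kappa)$ almost surely.

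Before the limit $T\to\infty$, confine the bridge of each edge to within $\eta/8$ of its chord. By (2.7), this changes its partition function by a factor of at most $2$, except with probability $C\exp(-c\eta^22^j)$. The sum of these probabilities over all edges tends to zero as $j\to\infty$. By (3.2), for large $j$ and $T$ the confined edges of $\mathcal P$ and of $\mathcal P'$ are independent. Letting $T\to\infty$ and then $j\to\infty$ proves the first assertion of (L5).

For the second, let $Y$ be a bounded continuous increasing function of the confined partition functions of $\mathcal P$. Let $f\ge0$ be a bounded continuous function of the rescaled path, supported at distance at least $\eta/2$ from $\mathcal P$. Work with the smooth potential $U=V_{a,r}$, and put $h_B(s,x)=\gamma_{a,r}(x-B_s)$. The Cameron–Martin formula gives
$$\mathbf E[fY]=\mathbb E_0\Big[f\cdot\mathbb E\frac{Y(U+h_B)}{Z_T(U+h_B)}\Big].$$
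On the support of $f$ we have $Y(U+h_B)=Y(U)$, by (3.2).

Pitt's theorem [19] states that increasing functions of Gaussian variables with nonnegative covariances are nonnegatively correlated. Here $Y$ is increasing and $1/Z_T$ is decreasing in the potential. Approximating both by finite sums over paths, we get
$$\mathbf E[fY]\le\mathbf E[f]\;\mathbb E[Y].$$
Let $a\to0$, then $T\to\infty$, then $j\to\infty$. The resulting inequality extends from continuous $f$ to indicators of Borel sets, and from continuous increasing functions of $M_{\mathcal P}(\kappa)$ to indicators of half-lines. This proves (L5). ∎
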